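\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\GG}{{\mathbf G}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\CB}{{\cal B}}
\newcommand{\CC}{{\cal C}}
\newcommand{\CD}{{\cal D}}
\newcommand{\CE}{{\cal E}}
\newcommand{\CI}{{\cal I}}
\newcommand{\CM}{{\cal M}}
\newcommand{\CO}{{\cal O}}
\newcommand{\CP}{{\cal P}}
\newcommand{\CS}{{\cal S}}
\newcommand{\CT}{{\cal T}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Mat}{{\rm Mat}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\sys}{{\rm sys}}
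\newcommand{\tr}{{\rm tr}}
\newcommand{\prf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hspace*{\fill}$\square$\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\pagestyle{myheadings} \markright{CLOSED GEODESICS IN HIGHER RANK...}

\title{The number of closed geodesics in higher rank spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.}
{\small In a compact irreducible locally symmetric space of rank $r\ge2$, the flat
through a typical closed geodesic of length $L$ is shown to have no independent period
shorter than $L^{3/2-\eps}$. It follows that there are $O(e^{hL}L^{-r+\eps})$ homotopy
classes of closed geodesics of length at most $L$, and that a conjecture of Deitmar
fails for every such space. We also obtain a prime geodesic theorem which counts each flat
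once, and a bound for class numbers. The proof uses an auxiliary polynomial on the group.}

\tableofcontents

\newpage

\begin{center} {\bf Introduction} \end{center}

A compact manifold of negative curvature and entropy $h$ carries asymptotically
$e^{hL}/hL$ closed geodesics of length at most $L$ \cite{Huber,Mar69}.
In a locally symmetric space of higher rank a closed geodesic moves in a flat, and the
known prime geodesic theorems count it with the volume of this flat as a weight
\cite{DL1,DL2,Deitmar,DGS,GGW}. In rank one the weight is the prime length, and partial
summation removes it. In higher rank it is a regulator, and the number of closed geodesics
itself has remained unknown \cite{Knieper}. Two predictions have been made for it,
both of the size one gets if a typical flat is as small as its shortest geodesic allows.
We show that a typical flat is much larger, and that both predictions fail for
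every compact irreducible space of higher rank.

Here are the results in more detail. Let $\Ga\bs G/K$ be such a space, of rank $r\ge2$.
A regular closed geodesic corresponds to a conjugacy class $[\ga]$ in $\Ga$, and it has a
vector valued length $v_\ga$ in the Weyl chamber $\fa^+$. The periods of its flat form a lattice
$\La_\ga\subset\fa$ which contains $v_\ga$ and whose covolume is the weight $\la_\ga$.
Let $\al_1,\dots,\al_r$ be the multiples of the simple roots whose sum is $2\rho$.
Deitmar \cite{Deitmar} proved that the sum of $\la_\ga$ over the classes with
$e^{\al_i(v_\ga)}\le T_i$ for all $i$ is asymptotic to $T_1\cdots T_r$, if the metric is suitably scaled.
For the number of these classes he conjectured
$$
\pi(T_1,\dots,T_r)\ \sim\ \frac{T_1}{\log T_1}\cdots\frac{T_r}{\log T_r},
$$
and he noted that this holds for products of rank one spaces.
Dang and Li \cite{DL2} proved the weighted theorem with an exponential error term. For the number $P(L)$ of
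homotopy classes of closed geodesics of length at most $L$ they obtained
$P(L)\ll e^{hL}L^{-(r+1)/2}$, and they expressed the hope that this power of $L$ is the true one.

Our main result, Theorem \ref{main}, concerns the lattices $\La_\ga$. Let $v\in\fa^+$, and put
$t=2\rho(v)$ and $s=\min_i\al_i(v)$. The classes with $|v_\ga-v|\le1$ have total weight
$O(e^t)$. We prove that for every $H\ge1$ those among them which have a period of length at most $Ht$
outside $\Z v_\ga$ have total weight
$$
O\bigl(t^C\,e^{t-cs/H^2}\bigr).
$$
Away from the walls this is a power saving for each fixed $H$, and it remains
effective up to $H\approx\sqrt{t/\log t}$. We deduce that
$$
P(L)\ \ll\ \frac{e^{hL}}{L^r}\,(\log L)^{(r-1)/2},
$$
and that the quotient of the two sides of Deitmar's conjecture tends to \emph{zero},
in whatever way the $T_i$ tend to infinity. We also deduce that the weighted prime geodesic theorem
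stays true, with an exponential error term, if each flat is counted only once. This was
expected in \cite{DL1}.

The closest earlier result is Diao's recent theorem on Pell's equation \cite{Diao}.
It says that $O(X^{1-c/\theta^2})$ of the integers $D<X$ have fundamental solution
below $D^\theta$, for $3\le\theta\le c\sqrt{\log X/\log\log X}$. This was the first bound with a saving for
all $\theta$ in a problem that goes back to Hooley \cite{Hooley}, and our exponent has
the same shape. Diao uses the approximate determinant method of Heath-Brown and Reuss
\cite{BP,HB,Reuss}, followed by the square sieve. Section \ref{aux} is a form of the same method, carried
out on the group. It shows that if many elements $\ga$ differ only along a short stretch of their
geodesics, then an extra element of their centralizers is a rational function of $\ga$.
The remaining steps are different, as a cocompact lattice contains no lines along which to sieve.
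We move the stretch along the geodesic and prove that one rational function serves for
a very large set of $\ga$. Such a function cannot have a pole, and a
morphism of the group which commutes with its argument is a power map.

The saving in $P(L)$ is a power of $L$. We do not decide whether the exponential growth rate of
$P(L)$ is smaller than $h$, and we do not treat non-cocompact lattices.

The appendix translates the bound into one for class numbers of totally real orders.

\section{The arithmetic lattice}\label{setup}

Let $G$ be a connected semisimple Lie group of real rank $r\ge2$, with finite center and without compact
factors. Let $\Ga\subset G$ be a torsion-free, cocompact, irreducible lattice.
Fix a maximal compact subgroup $K$, and let $o$ be the base point of the symmetric space $X=G/K$.
Let $A=\exp\fa$ be a maximal split torus adapted to $K$, and $M$ its centralizer in $K$. The metric gives a norm
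$|\cdot|$ on $\fa$. Let $\fa^+$ be the open positive Weyl chamber, and let $\al_1,\dots,\al_r$ be the
positive multiples of the simple roots with $\al_1+\dots+\al_r=2\rho$.
For $v\in\overline{\fa^+}$ put
$$
t(v)=2\rho(v),\qquad s(v)=\min_i\al_i(v).
$$
Then $s(v)\le t(v)\asymp|v|$. Implied constants, and the positive constants $c,C,c_1,C_1,\dots$, depend only
on $G$, $\Ga$ and the metric. Those without index may change from line to line.

Every $\ga\in\Ga$ is semisimple, so $\ga=x\exp(v_\ga)\,m\,x^{-1}$, where $v_\ga\in\overline{\fa^+}$ is unique
and $m\in K$ commutes with $\exp v_\ga$. The closed geodesics in the homotopy class $[\ga]$ have
length $|v_\ga|$. As in \cite{Deitmar}, let $\CE(\Ga)$ be the set of regular classes, that is, those with
$v_\ga\in\fa^+$. For such a class $m\in M$, and each element of the centralizer $\Ga_\ga$ has the form
$$
\eta=x\exp(w)\,m'x^{-1},\qquad w\in\fa,\ m'\in M.
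$$
We call $w$ the \emph{period} of $\eta$. Since $\Ga_\ga$ is torsion-free and cocompact in the centralizer $G_\ga$,
the period is an isomorphism of $\Ga_\ga$ onto a lattice $\La_\ga\subset\fa$, which depends only on $[\ga]$.
Its covolume is the weight $\la_\ga=\vol(\Ga_\ga\bs G_\ga)$ of \cite{Deitmar}. A nonzero period is at least
as long as the shortest closed geodesic, so $\la_\ga\gg1$.

By the arithmeticity theorem \cite[Ch.~IX]{Mar} and the description of commensurators in \cite{Borel},
there is a connected adjoint $\Q$-simple group $\GG$ such that $\GG(\R)^\circ$ is the product of $\Ad(G)$
with a compact group, and $\Ga$ is an arithmetic subgroup of $\GG(\Q)$. From now on $G$ denotes $\GG(\R)^\circ$.
The compact factor is absorbed in $K$ and $M$, and $X$, $v_\ga$, $\La_\ga$ do not change.

Over $\overline\Q$ the Lie algebra $\fg$ of $\GG$ is a sum of simple ideals, which the Galois group permutes transitively.
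Their tensor product is a Galois stable subspace of a symmetric power of $\fg$. It is thus a faithful,
absolutely irreducible representation defined over $\Q$. After choosing a $\Ga$-stable lattice in it we have
$$
\GG\subset\SL_n,\qquad\Ga\subset\SL_n(\Z).
$$
Only scalar matrices commute with $\GG$. As $\GG$ has trivial center, $\GG\to\PGL_n$ is a closed embedding.
We give $\Mat_n(\R)$ the operator norm for the maximum norm on $\R^n$.

Let $\CP_D$ be the space of functions on $G$ given by real polynomials of degree at most $D$ in the matrix
entries. It is stable under translations. For large $D$ its dimension $N_D$ is a polynomial in $D$ of degree
$d=\dim\GG$. A matrix function has \emph{degree at most $D$} if its entries lie in $\CP_D$. It is
\emph{integral} if its entries are given by polynomials with integer coefficients.
A subset of $\Ga$ is \emph{$D$-dense} if no nonzero element of $\CP_D$ vanishes on it.

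Choose a compact set $\Omega$ with $\Ga\Omega=G$, and let $C_0$ be the maximum of $1+{\rm dist}(o,xo)$ for
$x\in\Omega$. Define $\mu(g)\in\overline{\fa^+}$ by $g\in K\exp(\mu(g))K$. It satisfies
$|\mu(g_1gg_2)-\mu(g)|\le|\mu(g_1)|+|\mu(g_2)|$. For $u\in\overline{\fa^+}$ put
$$
\Ga(u)=\{\ga\in\Ga: |\mu(\ga)-u|\le2C_0\}.
$$
The formula for Haar measure in Cartan coordinates gives $\#\Ga(u)\ll e^{t(u)}$.

The first lemma is the non-concentration estimate of \cite{NS} and \cite[\S1.2]{GN}. We repeat the argument,
because we need the dependence on the degree.

\begin{lemma}\label{nc}
There is $0<\kappa<1$ such that for all $u\in\overline{\fa^+}$, all $D\ge1$ and all nonzero $f\in\CP_D$,
$$
\#\{\ga\in\Ga(u): f(\ga)=0\}\ \ll\ D\,e^{(1-\kappa)t(u)}.
$$
\end{lemma}

\prf
Expanding the coefficients in a basis of $\R$ over $\Q$, we may assume that $f$ is rational.
Finitely many cosets of the image of the integer points of the simply connected cover of $\GG$ cover $\Ga$.
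We translate and pull back, which changes $D$ and $C_0$ by bounded factors. So in this proof we may
assume that $\GG$ is simply connected and $\Ga=\GG(\Z)$.

Let $p$ be a large prime and $\Ga_p$ the principal congruence subgroup. Its index is $\gg p^d$ by strong
approximation. By Clozel's theorem \cite{Clozel}, in the form stated in \cite[\S1.5]{GN}, the
representations $L^2_0(\Ga_p\bs G)$ are $L^q$-integrable for some $q<\infty$ independent of $p$.
Hence by \cite{CHH} there is $\kappa_0>0$ such that
$$
|\langle g\phi,\psi\rangle|\ \ll\ e^{-\kappa_0t(\mu(g))}\,\|\phi\|_2\|\psi\|_2
$$
for $K$-invariant $\phi,\psi\in L^2_0(\Ga_p\bs G)$, uniformly in $p$.
Let $U=\{g:|\mu(g)|\le1\}$, and for $\delta\in\Ga$ let
$\phi_\delta(g)=\sum_{\ga\in\Ga_p}{\bf 1}_U(\delta^{-1}\ga g)$. This function is bounded uniformly and has
integral $\vol(U)$. Integrate $\langle g\phi_\delta,\phi_1\rangle$ over the set
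$|\mu(g)-u|\le2C_0+2$. Each element of $\Ga_p\delta\cap\Ga(u)$ contributes $\vol(U)^2$, so
$$
\#(\Ga_p\delta\cap\Ga(u))\ \ll\ e^{t(u)}\bigl(p^{-d}+e^{-\kappa_0t(u)}\bigr).
$$
The zero set of $f$ in $\GG$ has dimension $d-1$ and degree $O(D)$, unless it is empty. The same holds for the fiber at $p$
of its Zariski closure over $\Z$. So its integer points lie in $O(Dp^{d-1})$ residue classes.
Take $p\asymp e^{\kappa_0t(u)/d}$.
\qed

We need two algebraic facts.

\begin{lemma}\label{factor}
If $f,f'\in\Q[\GG]$ and $0\ne ff'\in\CP_D$, then $f\in\CP_{CD}$.
\end{lemma}

\prf
Work over $\C$, and let $W\in\fg$ be nilpotent. On a curve $z\mapsto g\exp(zW)$ with $ff'(g)\ne0$, the
function $ff'$ is a nonzero polynomial of degree at most $nD$, and hence so is $f$. Thus $W^{nD+1}f=0$.
As this holds for all nilpotent $W$, it holds for all right translates of $f$. So each highest weight $\varpi$
occurring in their span has $\langle\varpi,\al^\vee\rangle\le nD$ for all absolute simple roots $\al$.
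The monoid of dominant weights of $\GG$ is finitely generated, and $\varpi$ is a sum of $O(D)$ generators.
The corresponding representation therefore occurs in a tensor product of $O(D)$ members of a fixed finite list. Its matrix
coefficients have degree $O(D)$, and $f$ is a sum of such coefficients.
\qed

\begin{lemma}\label{power}
Let $\sigma:\GG\to\GG$ be a morphism of varieties over $\Q$ such that $\sigma(g)$ commutes with $g$ for all
$g$. Then there is $j\in\Z$ with $\sigma(g)=g^j$.
\end{lemma}

\prf
Work over $\C$, and let $T$ be a maximal torus. The elements of $T$ with centralizer $T$ are dense. So
$(x,y)\mapsto x^{-1}\sigma(xyx^{-1})x$ is a morphism $\GG\times T\to T$. An invertible regular function on a
connected group is a constant times a character \cite{Ros}, and $\GG$ has no characters. Therefore
$$
x^{-1}\sigma(xyx^{-1})x=z\,\psi(y)
$$
with $z\in T$ and an endomorphism $\psi$ of $T$. Putting $y=1$ shows that $z$ is central, so $z=1$.
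Taking $x$ in the normalizer of $T$ shows that $\psi$ commutes with the Weyl group. The reflection representations
of the simple factors are irreducible and mutually inequivalent. So on the $i$-th factor $\psi$ is
a power map, with exponent $j_i$ say. Since semisimple elements are dense, $\sigma(g)=(g_i^{j_i})_i$ for all $g=(g_i)_i$.
The differential of $\sigma$ at $1$ is defined over $\Q$, and the Galois group permutes the factors transitively. So all $j_i$ are equal.
\qed

Now fix $v\in\overline{\fa^+}$, and write $t=t(v)$ and $s=s(v)$. Assume $t\ge2$.
Let $\CB$ be the set of all $\ga\in\Ga$ with $v_\ga\in\fa^+$ and $|v_\ga-v|\le1$ which can be written as
$$
\ga=x_\ga\exp(v_\ga)\,m\,x_\ga^{-1},\qquad x_\ga\in\Omega,\ m\in M.
$$
We fix such an $x_\ga$ for each $\ga\in\CB$. Note that $\CB\subset\Ga(v)$.

\begin{lemma}\label{reps}
Each class $[\ga]\in\CE(\Ga)$ with $|v_\ga-v|\le1$ has $\gg\la_\ga$ elements in $\CB$. In particular
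the sum of $\la_\ga$ over these classes is $O(e^t)$.
\end{lemma}

\prf
Write $\ga=x\exp(v_\ga)mx^{-1}$. For $y\in\fa$ choose $\delta_y\in\Ga$ with $\delta_yx\exp y\in\Omega$. Then
$\delta_y\ga\delta_y^{-1}\in\CB$. If $y$ and $y'$ give the same element, then $\delta_y^{-1}\delta_{y'}$ lies in
$\Ga_\ga$, and its period $w$ satisfies $|w+y'-y|\le2C_0$. So $\fa/\La_\ga$ is covered by balls of radius
$2C_0$, one for each element of $[\ga]\cap\CB$.
\qed

The Picard group of $\GG$ is finite \cite[\S6]{Sansuc}. Let $n_0$ be its order and put
$$
\eps=\frac{\kappa}{6n^2n_0}.
$$
Call $\ga\in\CB$ \emph{generic} if every integer matrix of norm at most $e^{\eps t}$ which commutes with $\ga$ is
scalar. There are $O(e^{n^2\eps t})$ integer matrices $\xi$ of this size. If $\xi$ is not scalar, then some entry of
$g\xi-\xi g$ is a nonzero element of $\CP_1$. Lemma \ref{nc} therefore gives
\begin{equation}\label{generic}
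\#\{\ga\in\CB:\ga\mbox{ is not generic}\}\ \ll\ e^{(1-\kappa/2)t}.
\end{equation}

\section{The auxiliary polynomial}\label{aux}

We keep $v,t,s$ and $\CB$, and we assume that $s$ exceeds a suitable constant.
Let $H\ge1$, and let $w\in\fa$ with $|w|\le Ht$. Let $\CS$ be a subset of $\CB$, and suppose that for each
$\ga\in\CS$ we are given an element $\eta_\ga\in\Ga_\ga$ whose period has distance at most $1$ from $w$.

\begin{theorem}\label{interp} (Auxiliary Polynomial)\\
There is a constant $C_1$ with the following property. Let $D\ge C_1Ht/s$ be an integer and let $R\ge1$.
Let $S\subset\CS$ be $D$-dense, and assume that there are $a,b\in\Ga$ with $\|a^{-1}\ga b^{-1}\|\le e^R$ for all
$\ga\in S$. Then there is a nonzero integral matrix function $Q$ of degree at most $D$ such that for every
$\ga\in S$ the matrix $Q(\ga)$ commutes with $\ga$, and
$$
\log\|Q(\ga)\eta_\ga^{-1}\|\ \le\ C_1\Bigl(DR+\frac{H^2t^2}{sD}\Bigr).
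$$
\end{theorem}

The matrices $\eta_\ga$ can have norm as large as $e^{CHt}$. The theorem is useful because its bound can
be made smaller than $\eps t$.

\medskip
\prf
For $\ga\in\CB$ put $\Phi(\ga)=x_\ga\exp(-w)x_\ga^{-1}$. For $\ga\in\CS$ the matrices $\eta_\ga\Phi(\ga)$ and
$\Phi(\ga)^{-1}\eta_\ga^{-1}$ are bounded. Choose $C_2$ such that $\|\eta_\ga\|$, $\|\Phi(\ga)\|$ and the
eigenvalues of $\exp(-w)$ are $O(e^{C_2Ht})$. We first approximate $\Phi$ by a polynomial.

\begin{lemma}\label{approx}
There are an integer $J$ with $1\le J\ll Ht/s$, a matrix function $\Psi$ of degree at most $J$, and a function
$\beta:\CB\to\R$ with $e^{-CJ}\le|\beta|\le e^{CJ}$, such that for all $\ga\in\CB$,
$$
\|\beta(\ga)^{-1}\Psi(\ga)-\Phi(\ga)\|\ \ll\ e^{-C_2Ht}.
$$
\end{lemma}

\prf
Take the top exterior powers of the nilradicals of the standard maximal parabolic subalgebras. These are lines, stable
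under the minimal parabolic subgroup, whose $A$-weights form a basis of $\fa^*$. So some tensor product of them has
a weight $\omega$ with the following property: the distinct weights $\nu$ of $A$ on $\R^n$ take distinct values at the vector
$y_\omega\in\fa$ dual to $\omega$ under the Killing form $B$. Let $\tau$ be the representation generated by this line.
The line is the $\omega$-weight space, and every other weight is $\omega$ minus a sum of simple roots.
The group $M$ acts on the line by $\pm1$. Let $\Pi$ be the projection onto the line along the other weight spaces, and
put $\Pi_x=\tau(x)\Pi\tau(x)^{-1}$. For $W\in\fg$ one has
$$
B(\Ad(x)y_\omega,W)=\tr(\Pi_x\,d\tau(W)),
$$
as one checks for $x=1$ on the root space decomposition. So $\Ad(x)y_\omega$ is a linear function of $\Pi_x$.
Let $E_\nu$ be the projection of $\R^n$ onto the $\nu$-weight space. By the choice of $\omega$, the matrix
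$xE_\nu x^{-1}$ is a fixed polynomial in the matrix of $\Ad(x)y_\omega$. Hence $xE_\nu x^{-1}=F_\nu(\Pi_x)$ for
polynomial maps $F_\nu$. Using $\tr\,\Pi_x=1$ we make all $F_\nu$ homogeneous of one degree $m_0\ge1$.

For $\ga\in\CB$ let $\theta(\ga)=\pm e^{\omega(v_\ga)}$ be the eigenvalue of $\tau(\ga)$ on the image of
$\Pi_{x_\ga}$. As $s$ is large and $\Omega$, $M$ are compact, we have for all $j\ge1$
$$
\theta(\ga)^{-j}\tau(\ga)^j=\Pi_{x_\ga}+O(e^{-c_1js}).
$$
Take $j=\lceil2C_2Ht/(c_1s)\rceil$ and put
$$
\Psi(g)=e^{-jm_0\omega(v)}\sum_\nu e^{-\nu(w)}F_\nu(\tau(g)^j),\qquad
\beta(\ga)=\bigl(\theta(\ga)e^{-\omega(v)}\bigr)^{jm_0}.
$$
Then $\Psi$ has degree at most $J=Cj$, and $\beta^{-1}\Psi=\sum_\nu e^{-\nu(w)}F_\nu(\theta^{-j}\tau^j)$ on $\CB$.
Since $\Phi(\ga)=\sum_\nu e^{-\nu(w)}F_\nu(\Pi_{x_\ga})$, the lemma follows.
\qed

Let $N=N_D$. Choose a basis $f_1,\dots,f_N$ of $\CP_D$ consisting of monomials of degree at most $D$ in the entries of
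$a^{-1}gb^{-1}$. These functions are integral, and bounded by $e^{DR}$ on $S$. Choose
$\ga_1,\dots,\ga_N\in S$ such that $\Delta=|\det(f_i(\ga_j))|$ is maximal. As $S$ is $D$-dense, $\Delta$ is a positive integer,
and
$$
\Delta\ \le\ N!\,e^{DRN}\ \le\ e^{CDRN}.
$$
Let $L_1,\dots,L_N\in\CP_D$ be the basis with $L_j(\ga_i)=\delta_{ij}$. By Cramer's rule and the maximality of
$\Delta$ we have $|L_j|\le1$ on $S$. The $\Z$-span of the $L_j$ contains that of the $f_i$ with index $\Delta$.
For $z\in\Z^N$ put
$$
Q_z=\sum_{j=1}^Nz_j\,L_j\,\eta_{\ga_j}.
$$
Then $Q_z$ is integral for all $z$ in a subgroup of $\Z^N$ of index at most $\Delta^{n^2}$.

Let $\CI$ be the interpolation operator $\CI F=\sum_jF(\ga_j)L_j$. Let $\CT(z)$ be the pair of matrix functions
$$
Q_z(g)g-gQ_z(g),\qquad Q_z\Psi-\CI(Q_z\Psi).
$$
It depends linearly on $z$. Both functions have degree at most $D+J$ and vanish at $\ga_1,\dots,\ga_N$. So $\CT(z)$ lies
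in a real vector space of dimension
$$
N'=2n^2(N_{D+J}-N_D)\ \ll\ NJ/D.
$$
If $C_1$ is large, then $N'\le N/2$. Give this space the supremum seminorm over $S$. On $S$ the matrices $\ga$, $\eta_\ga$
and $\Psi(\ga)$ have norm at most $e^{CHt}$. So $\|\CT(z)\|\le U\max|z_j|$ with $U=Ne^{CHt}$.

Let $Y$ be the least positive integer with $Y^{N/2}\ge\Delta^{n^2}(9U)^{N'}$. Then
$$
\log Y\ \ll\ DR+\frac{JHt}{D}.
$$
The ball of radius $YU$ is covered by $(9YU)^{N'}$ balls of radius $1/4$. The box $\{0,\dots,Y\}^N$ has more
than $\Delta^{n^2}(9YU)^{N'}$ points. Two of them lie in the same coset of the above subgroup and are mapped by $\CT$ into the
same small ball. Their difference $z$ is nonzero and satisfies $|z_j|\le Y$ and $\|\CT(z)\|<1$, and $Q=Q_z$ is integral.
We have $Q\ne0$, since $Q(\ga_j)=z_j\eta_{\ga_j}$.

Let $\ga\in S$. The commutator of $Q(\ga)$ and $\ga$ is an integer matrix of norm less than $1$, so it vanishes.
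By Lemma \ref{approx} we have $\|\eta_{\ga_j}\Psi(\ga_j)\|\ll e^{CJ}$, and therefore
$$
\|Q(\ga)\Psi(\ga)\|\ \le\ 1+\Bigl\|\sum_jz_jL_j(\ga)\,\eta_{\ga_j}\Psi(\ga_j)\Bigr\|\ \ll\ NYe^{CJ}.
$$
Further, $\|Q(\ga)\|\ll NYe^{C_2Ht}$. A second application of Lemma \ref{approx} gives
$\|Q(\ga)\Phi(\ga)\|\ll NYe^{CJ}$. The same bound holds for $Q(\ga)\eta_\ga^{-1}$, because
$\Phi(\ga)^{-1}\eta_\ga^{-1}$ is bounded. As $J+\log N\ll DR$ and $J\ll Ht/s$, the theorem follows.
\qed

\section{The periods of a flat}\label{periods}

The central result of the paper is the following.

\begin{theorem}\label{main} (Period Theorem)\\
There are $c,C>0$ with the following property. Let $v\in\overline{\fa^+}$ with $t=t(v)\ge2$, let $s=s(v)$, and let
$H\ge1$. Let $\CE(v,H)$ be the set of all $[\ga]\in\CE(\Ga)$ with $|v_\ga-v|\le1$ such that $\La_\ga$ contains a
vector of length at most $Ht$ outside $\Z v_\ga$. Then
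$$
\sum_{[\ga]\in\CE(v,H)}\la_\ga\ \le\ C\,t^C\exp\Bigl(t-\frac{cs}{H^2}\Bigr).
$$
\end{theorem}

The rest of this section is devoted to the proof. We begin with the parameters. Put
$$
D=\Bigl\lceil\frac{C_3H^2t}{s}\Bigr\rceil,\qquad k=\Bigl\lceil\frac{H^2t}{c_2s}\Bigr\rceil,\qquad R=\frac tk,
$$
where $C_3\ge C_1$ and $c_2\le1/2$. Then $k\ge2$ and $c_2s/2H^2\le R\le c_2s/H^2$, and
$$
DR\le2C_3c_2t,\qquad\frac{H^2t^2}{sD}\le\frac t{C_3}.
$$
If $R\ge1$, then the elements of $\Ga(2v/k)$ have norm at most $e^{C_4R}$ for some $C_4\ge1$. We choose first $C_3$ large and then $c_2$ small,
so that the bound in Theorem \ref{interp}, with $C_4R$ in place of $R$, is at most $\eps t$.

If $t$ or $s/(H^2\log t)$ is bounded, then Theorem \ref{main} follows from Lemma \ref{reps} by enlarging $C$. (This includes the case $s=0$.)
So we may assume that $t$ and $s$ are large and that
\begin{equation}\label{range}
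e^{\kappa R/2}\ge t^2,\qquad D\ll t,\qquad k\ll t/\log t,\qquad H\le t.
\end{equation}

By Lemma \ref{reps} it is enough to bound the number of $\ga\in\CB$ with $[\ga]\in\CE(v,H)$.
By (\ref{generic}) we need only count the generic ones. Cover the ball of radius $Ht$ in $\fa$ by
$O(t^{2r})$ unit balls with centers in it, and let $w$ be one of the centers. Let $\CS$ be the set of generic $\ga\in\CB$ for which
there is $\eta_\ga\in\Ga_\ga$, not a power of $\ga$, with period within $1$ of $w$. Fix such an $\eta_\ga$ for
each $\ga\in\CS$. It suffices to prove
\begin{equation}\label{goal}
\#\CS\ \ll\ t^2e^{t-\kappa R/2}.
\end{equation}
A nonzero matrix function $Q$ defines a rational map $[Q]$ from $\GG$ to $\PP(\Mat_n)$.

\begin{lemma}\label{glue}
Suppose that (\ref{goal}) fails, with a sufficiently large implied constant. Then there are a rational map $\sigma$ from
$\GG$ to $\PP(\Mat_n)$ and a set $\CC\subset\CS$ with $\#\CC\ge e^{(1-2\kappa/3)t}$ such that the following holds.
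For each $\ga\in\CC$ there is an integral $Q$ of degree at most $D$ with $[Q]=\sigma$ and
$$
Q(\ga)=m\,\eta_\ga,\qquad m\in\Z,\quad0<|m|\le e^{\eps t}.
$$
\end{lemma}

\prf
We cut each geodesic into $k$ pieces. For $\ga\in\CS$ and $0\le i\le k$ choose $a_i=a_i(\ga)\in\Ga$ such that
$a_io$ is within $C_0$ of $x_\ga\exp(iv/k)o$. We can and do take $a_0=1$ and $a_k=\ga$. Put
$b_i=a_i^{-1}\ga$. For $i\le j$ we have $a_i^{-1}a_j\in\Ga((j-i)v/k)$.
The distance between two geodesics of $X$ is convex. So $a_io$ is within $2C_0$ of the point which divides the
segment from $o$ to $a_{i+1}o$ in the ratio $i:1$. In the same way, $a_i^{-1}a_{i+1}o$ is within $2C_0$ of a specified point of
the segment from $o$ to $b_io$. This shows:
\begin{equation}\label{branch}
a_{i+1}\mbox{ leaves }O(1)\mbox{ choices for }a_i,\mbox{ and }b_i\mbox{ leaves }O(1)\mbox{ choices for }b_{i+1}.
\end{equation}

For $1\le i\le k-1$, an \emph{$i$-block} is the set of all $\ga\in\CS$ with given $a_{i-1}$ and $b_{i+1}$.
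It is contained in $a_{i-1}\Ga(2v/k)b_{i+1}$, and there are $O(e^{t-2R})$ nonempty $i$-blocks.
For each $D$-dense block fix a function $Q$ as in Theorem \ref{interp}. For $\ga$ in the block,
$Q(\ga)\eta_\ga^{-1}$ is an integer matrix of norm at most $e^{\eps t}$ which commutes with $\ga$. Since $\ga$ is
generic, we get $Q(\ga)=m\eta_\ga$ with $m\in\Z$ and $|m|\le e^{\eps t}$.

Remove from $\CS$ all blocks which are not $D$-dense, and from each other block the elements with $Q(\ga)=0$.
By Lemma \ref{nc}, each block accounts for $O(De^{2(1-\kappa)R})$ removals. So the total is
$O(kDe^{t-2\kappa R})$. Call the remaining set $\CS_1$.

For $0\le i\le k-1$, an \emph{$i$-cell} is the set of all $\ga\in\CS_1$ with given $a_{i-1}$, $a_i$, $b_{i+1}$ and
$b_{i+2}$, where indices outside $[0,k]$ are ignored. It is contained in $a_i\Ga(v/k)b_{i+1}$. It lies in an
$i$-block if $i\ge1$, and in an $(i+1)$-block if $i\le k-2$. By (\ref{branch}) there are $O(e^{t-R})$ nonempty $i$-cells.
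As long as some cell has a positive number of remaining elements which is less than $e^{(1-\kappa/2)R}$, remove these
elements. This happens at most once for each cell, so $O(ke^{t-\kappa R/2})$ elements are lost.
Since (\ref{goal}) fails, the remaining set $\CS_2$ is not empty. From now on a cell means a nonempty intersection of a
cell with $\CS_2$. Every cell now has at least $e^{(1-\kappa/2)R}$ elements. By Lemma \ref{nc} and (\ref{range}), every
cell is $2D$-dense.

Let $\ga\in\CS_2$ and $1\le i\le k-2$. Let $Q$ and $Q'$ belong to the $i$-block and the $(i+1)$-block of $\ga$.
At each point $\ga'$ of the $i$-cell of $\ga$, both $Q(\ga')$ and $Q'(\ga')$ are multiples of $\eta_{\ga'}$. The
$2\times2$ minors formed from the entries of $Q$ and $Q'$ have degree at most $2D$ and vanish on this cell. So they
vanish identically, and $[Q]=[Q']$. Thus all $k-1$ blocks of $\ga$ give the same rational map $\sigma_\ga$. As each cell lies in
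a block, $\sigma_\ga$ is constant on cells.

Let $\sigma$ be one of these maps, and $\CC=\{\ga\in\CS_2:\sigma_\ga=\sigma\}$. This set contains all cells of all its elements. Let
$\nu_i$ be the number of values of $a_i$ on $\CC$, so that $\nu_0=1$ and $\nu_k=\#\CC$. On an $i$-cell, $a_i$ and $b_{i+1}$ are
constant, and therefore $a_{i+1}=\ga b_{i+1}^{-1}$ is injective. So the pair $(a_i,a_{i+1})$ takes at least
$\nu_ie^{(1-\kappa/2)R}$ values on $\CC$. By (\ref{branch}) it takes at most $C\nu_{i+1}$ values. Hence
$$
\#\CC\ \ge\ C^{-k}e^{(1-\kappa/2)t}\ \ge\ e^{(1-2\kappa/3)t},
$$
where the last step uses $k\ll t/\log t$.
\qed

\begin{lemma}\label{regular}
In the situation of Lemma \ref{glue}, the map $\sigma$ is a morphism from $\GG$ to $\GG\subset\PGL_n$, defined over $\Q$, and
$\sigma(g)$ commutes with $g$.
\end{lemma}

\prf
By Lemma \ref{nc}, a function of degree $O(D)$ which vanishes on $\CC$ is zero. Take one of the functions $Q$.
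For every $\ga\in\CC$ the matrix $Q(\ga)$ is a multiple of $\eta_\ga$, possibly zero. So the commutator of $Q(g)$
with $g$ vanishes identically. The same goes for $F\circ Q$, where $F$ runs through a fixed finite set of homogeneous equations for
the closure of $\GG$ in $\PP(\Mat_n)$. As $\GG$ is closed in $\PGL_n$, it follows that $\sigma$ is a rational map from
$\GG$ to $\GG$ over $\Q$, and that it is regular on $\{\det Q\ne0\}$ for each of the functions $Q$.

Assume that $\sigma$ is not a morphism. Since $\GG$ is smooth and affine, some entry of $\sigma$ has a pole along a prime
divisor $Z$ of the $\Q$-variety $\GG$. All the functions $\det Q$ vanish on $Z$. There is $f\in\Q[\GG]$ with divisor $n_0Z$.
This function is not constant, and it divides each $(\det Q)^{n_0}$ in $\Q[\GG]$. By Lemma \ref{factor} it has degree $O(D)$.
We shall show that $f$ takes few values on a large part of $\CC$.

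We need a substitute for the content of a polynomial. Let $\Z[\GG]$ be the ring of integral functions. We claim that there are a
subset $\CC'\subset\CC$ with $\#\CC'\gg\#\CC$, and for each prime $p$ a $\Z$-valued valuation $v_p$ on $\Q[\GG]$ extending the
$p$-adic one, such that
$$
v_p\ge0\mbox{ on }\Z[\GG],\qquad v_p(\phi(\ga))\ge v_p(\phi)\quad\mbox{for }\phi\in\Q[\GG],\ \ga\in\CC'.
$$
For $p$ outside a finite set depending only on $\GG\subset\SL_n$, the ring $\Z[\GG]/p$ is a domain. There we let $v_p(\phi)$ be the largest
$j$ with $\phi\in p^j\Z_{(p)}[\GG]$. For an exceptional $p$, cover the compact $p$-adic manifold
$\GG(\Q_p)\cap\Mat_n(\Z_p)$ by finitely many open sets, each the image of $\Z_p^d$ under a map $\iota$ whose entries are power
series with coefficients in $\Z_p$ tending to $0$. Let $\CC'$ be a subset of positive proportion which lies in a single such
image for each exceptional $p$. Let $v_p(\phi)$ be the least valuation of a coefficient of $\phi\circ\iota$. It is finite for
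$\phi\ne0$, as open sets are Zariski dense, and it is additive by Gauss's lemma. This proves the claim.

The function $f$ is nonzero on $\CC'$, and comparing with one of its values shows that $v_p(f)=0$ for almost all $p$. Multiply $f$ by a
rational number so that $v_p(f)=0$ for all $p$. Let $\ga\in\CC'$, and let $Q$ and $m$ belong to $\ga$ as in Lemma \ref{glue}.
Write $(\det Q)^{n_0}=ff'$. Then $v_p(f')\ge0$ for all $p$. So $f(\ga)$ and $f'(\ga)$ are integers, and their product is
$m^{nn_0}\ne0$. Hence
$$
|f(\ga)|\ \le\ e^{nn_0\eps t}\ \le\ e^{\kappa t/6}.
$$
Now apply Lemma \ref{nc} to $f-j$ for each integer $j$ of this size. We get
$\#\CC'\ll t\,e^{(1-5\kappa/6)t}$. For large $t$ this contradicts the lower bound for $\#\CC$.
\qed

Suppose now that (\ref{goal}) fails. By Lemmas \ref{glue}, \ref{regular} and \ref{power} we have $\sigma(g)=g^j$ for some
integer $j$. For $\ga\in\CC$ the matrix $Q(\ga)$ is a nonzero multiple of $\eta_\ga$, so $\eta_\ga=\sigma(\ga)=\ga^j$.
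This contradicts the choice of $\eta_\ga$. Thus (\ref{goal}) holds. Since $R\gg s/H^2$, Theorem \ref{main} is proved.
\qed

\section{The number of closed geodesics}\label{count}

Let $\pi(T_1,\dots,T_r)$ be the number of classes $[\ga]\in\CE(\Ga)$ with $e^{\al_i(v_\ga)}\le T_i$ for all $i$.
Let $P(L)$ be the number of all conjugacy classes, regular or not, with $|v_\ga|\le L$. Let $h$ be the
maximum of $2\rho$ on the unit sphere of $\fa$. It is the entropy of the geodesic flow.

\begin{theorem}\label{counting} (Counting Theorem)\\
(a) Let $T_1,\dots,T_r\ge3$. Put $t=\log(T_1\cdots T_r)$ and $s=\min_i\log T_i$. Then
$$
\pi(T_1,\dots,T_r)\ \ll\ \frac{T_1\cdots T_r}{t^r}\Bigl(1+\frac s{\log t}\Bigr)^{-(r-1)/2}.
$$
In particular,
$$
\pi(T_1,\dots,T_r)\ \ll\ \sqrt{\frac{\log t}{t}}\ \prod_{i=1}^r\frac{T_i}{\log T_i},
$$
so the conjecture at the end of Section 3 of \cite{Deitmar} is false for $\Ga$.\\
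(b) For $L\ge2$,
$$
P(L)\ \ll\ \frac{e^{hL}}{L^r}\,(\log L)^{(r-1)/2}.
$$
\end{theorem}

Both parts are obtained by summing a local estimate.

\begin{lemma}\label{local}
Let $v\in\overline{\fa^+}$ with $t=t(v)\ge2$ and $s=s(v)$. The number of $[\ga]\in\CE(\Ga)$ with $|v_\ga-v|\le1$ is
$O(e^t\chi(v))$, where
$$
\chi(v)=t^{-r}\Bigl(1+\frac s{\log t}\Bigr)^{-(r-1)/2}.
$$
\end{lemma}

\prf
We may assume that $t$ is large. If $c_3$ is small and $\La_\ga$ has a nonzero vector of length at most $c_3t$, then no element of
$[\ga]\cap\CB$ is generic. By (\ref{generic}) there are $O(e^{(1-\kappa/2)t})$ such classes, and we discard them.
The others have $\la_\ga\gg t^r$, and their total weight is $O(e^t)$ by Lemma \ref{reps}.
This proves the lemma when $s/\log t$ is bounded.

Otherwise take $c$ and $C$ from Theorem \ref{main} and define $H\ge1$ by $cs/H^2=(C+2r)\log t$. Since $\la_\ga\gg1$, the set
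$\CE(v,H)$ has $O(e^tt^{-2r})$ elements, and we discard these too. For the remaining classes the first successive minimum of
$\La_\ga$ is $\gg t$ and all others exceed $Ht$. Minkowski's second theorem gives
$\la_\ga\gg t^rH^{r-1}\gg\chi(v)^{-1}$, and Lemma \ref{reps} finishes the proof.
\qed

\noindent{\bf Proof of Theorem \ref{counting}: }
For (a), let $v_0$ be the point with $\al_i(v_0)=\log T_i$. Cover the box $0\le\al_i\le\log T_i$ by unit balls whose
centers $v$ form a $1$-separated subset of the box. The centers with $t(v)<2$ contribute $O(1)$. For the others,
$$
e^{t(v)}\le T_1\cdots T_r\,e^{-c|v-v_0|},\qquad\chi(v)\ll\chi(v_0)(1+|v-v_0|)^{2r}.
$$
Summing Lemma \ref{local} over $v$ gives the first bound. The second follows from
$\prod_i\log T_i\le st^{r-1}$ and $s\le t$.

For (b), cover the set $\{u\in\overline{\fa^+}:|u|\le L\}$ in the same way. On the unit sphere, $2\rho$ attains its maximum at a single point,
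and this point lies in $\fa^+$. So there is $\delta>0$ such that all centers with $t(v)\ge(h-\delta)L$ satisfy
$$
s(v)\asymp t(v)\asymp L,\qquad|v|\ge2L/3.
$$
Call these centers \emph{principal}. Every class with $|v_\ga-v|\le1$ meets $\Ga(v)$, because it has an element
$x\exp(v_\ga)mx^{-1}$ with $x\in\Omega$ and $m\in K$. So the other centers contribute $O(L^re^{(h-\delta)L})$ classes.
For a principal center and large $L$ all classes with $|v_\ga-v|\le1$ are regular, and
$\chi(v)\ll L^{-r}(\log L/L)^{(r-1)/2}$. Finally,
$$
\sum_ve^{t(v)}\ \ll\ \int_{|u|\le L+1}e^{2\rho(u)}\,du\ \ll\ L^{(r-1)/2}e^{hL}.
$$
Now apply Lemma \ref{local}.
\qed

We turn to the flats themselves. A \emph{periodic torus} is a compact $A$-orbit $F$ in $\Ga\bs G/M$. Let $\La(F)\subset\fa$ be its
lattice of periods and $\vol(F)$ the covolume. Let $\sys(F)$ be the least length of a vector in $\La(F)\cap\fa^+$.
If $F$ is the orbit of $\Ga xM$, then the group $\Ga\cap xAMx^{-1}$ injects into $A$. It is therefore abelian, and equal to the centralizer of each of its
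regular elements. So $\CE(\Ga)$ is in bijection with the set of pairs $(F,u)$ with $u\in\La(F)\cap\fa^+$, in such a way that
$u=v_\ga$ and $\La(F)=\La_\ga$. Let $V(L)\asymp L^{(r-1)/2}e^{hL}$ be the volume of a ball of radius $L$ in $X$.
Dang and Li \cite{DL2} proved that there are constants $C_\Ga,\delta'>0$ with
\begin{equation}\label{DL}
\sum_{[\ga]\in\CE(\Ga),\ |v_\ga|\le L}\la_\ga\ =\ C_\Ga V(L)\bigl(1+O(e^{-\delta'L})\bigr).
\end{equation}
In this sum a torus occurs as often as it has periods in $\fa^+$ of length at most $L$.

\begin{theorem}\label{once} (Prime Torus Theorem)\\
There is $c>0$ such that, as $L\to\infty$,
$$
\sum_{F:\ \sys(F)\le L}\vol(F)\ =\ C_\Ga V(L)\bigl(1+O(e^{-cL})\bigr).
$$
All but a fraction $O(1/L)$ of this sum comes from tori for which the second successive minimum of $\La(F)$ is
$\gg L^{3/2}/\sqrt{\log L}$.
\end{theorem}

\prf
The sum differs from (\ref{DL}) by at most the weight of those classes with $|v_\ga|\le L$ for which $\La_\ga\cap\fa^+$ contains a second
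vector of length at most $L$. Use the covering from the proof of Theorem \ref{counting}(b). By Lemma \ref{reps}, the centers which are not
principal contribute weight $O(L^re^{(h-\delta)L})$. Near a principal center we have $|v_\ga|>L/2$, so the second vector is not in
$\Z v_\ga$. Theorem \ref{main}, with a bounded $H$, shows that these classes have weight $O(L^Ce^{(h-c)L})$. This proves the first
assertion. For the second, apply Theorem \ref{main} at the principal centers with $H$ a small multiple of $\sqrt{L/\log L}$.
\qed

So if the tori are ordered by systole and weighted by volume, then their period lattices, scaled to covolume one, leave every compact subset of
the space of lattices. This complements the density of such shapes proved in \cite{DGL} for $\PGL_n(\Z)$.

The weight $\la_\ga$ is a regulator, and regulators are expected to be typically as large as a power of the discriminant, that is,
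exponentially large in $|v_\ga|$. Theorem \ref{main} reaches only a power of $|v_\ga|$. The expectation suggests the following statement, which we cannot prove.

\begin{conjecture}
For every torsion-free cocompact irreducible lattice of higher rank,
$$
\limsup_{L\to\infty}\frac{\log P(L)}{L}\ <\ h.
$$
\end{conjecture}

\appendix
\section{Appendix: A bound for class numbers}

The appendix of \cite{Deitmar} gives an asymptotic formula for a sum of class numbers times regulators. Here we bound the sum of the
class numbers alone.

Let $q\ge3$ be a prime and $r=q-1$. Let $\Sigma$ be a finite set of at least two primes. Consider the orders $\CO$ in totally real fields
$F$ of degree $q$ such that, for each $p\in\Sigma$, the algebra $F\otimes\Q_p$ is a field and $\CO$ is maximal at $p$. Let
$h(\CO)$ be the order of the Picard group. Let ${\cal U}(T_1,\dots,T_r)$ be the set of isomorphism classes of pairs $(\CO,u)$, where
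$u\in\CO^\times$ has norm $1$ and its conjugates can be ordered so that
$$
1\ <\ |u_i/u_{i+1}|^{i(q-i)}\ \le\ T_i,\qquad i=1,\dots,r.
$$

\begin{theorem}
For $T_1,\dots,T_r\ge3$, and with $t$ and $s$ as in Theorem \ref{counting},
$$
\sum_{(\CO,u)\in{\cal U}(T_1,\dots,T_r)}h(\CO)\ \ll_{q,\Sigma}\
\frac{T_1\cdots T_r}{t^r}\Bigl(1+\frac s{\log t}\Bigr)^{-(r-1)/2}.
$$
\end{theorem}

When the $\log T_i$ are comparable, this saves a factor $(t/\log t)^{(r-1)/2}$ over what a lower bound $\gg t^r$ for the regulator
would give.

\medskip
\prf
We use the dictionary of \cite{Deitmar}. Let $\CD$ be a division algebra of degree $q$ over $\Q$ ramified exactly at $\Sigma$, and $\CM$ a
maximal order. The group $\Ga$ of units of reduced norm $1$ is a cocompact lattice in $\SL_q(\R)$. It is torsion-free, because $q$ is an
odd prime, and $\CM^\times=\pm\Ga$. Here $\al_i$ is $i(q-i)$ times the $i$-th simple root. An embedding of $F$ in $\CD$ with
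$F\cap\CM=\CO$ sends $u$ to an element of $\Ga$ whose class is counted by $\pi(T_1,\dots,T_r)$, and this class determines the pair
$(\CO,u)$. By Theorem \ref{counting} it suffices to find $h(\CO)$ such classes for each pair.

The condition at $\Sigma$ implies that $F$ embeds in $\CD$. Some maximal order meets $F$ in $\CO$: at $p\in\Sigma$ take the unique local maximal order,
and at $p\notin\Sigma$ take the endomorphism ring of the $\Z_p$-module $\CO\otimes\Z_p$. By Eichler's theorem \cite[\S34]{Reiner}, all right
ideals of $\CM$ are principal, so all maximal orders are conjugate. We may thus assume $F\cap\CM=\CO$. Let a hat denote profinite completion.
For a finite idele $a$ of $F$ write $a\hat\CM=b\hat\CM$ with $b\in\CD^\times$. Then $x\mapsto b^{-1}xb$ is another embedding of the required
kind. If $a$ and $a'$ give conjugate images of $u$, then $b'\in F^\times b\CM^\times$, and so $a'\in F^\times a\,\hat\CO^\times$.
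Distinct elements of the Picard group therefore give distinct classes.
\qed

\end{document}
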